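\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\hs}[1]{\left\|#1\right\|_2}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{On Lower Bounds for the Lyapunov Exponents of the Anderson Model on a Strip}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the sum of the non-negative Lyapunov exponents of the Anderson model on a strip of width $W$ is at least $cW$, for every non-degenerate potential. We also bound the smallest of these exponents, for which the earlier estimates were exponentially small in $W$. It is at least $cW^{-2}(\log W)^{-22}$ for every lower semicontinuous density, including the uniform one. For regular densities with stretched exponential or heavier tails we prove the conjectured bound $cW^{-1}$. For regular densities that are positive everywhere, such as the Gaussian, we obtain $cW^{-1-\epsilon}$.
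\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the random operators on $l^2(\Z,\CC^W)$ given by
\begin{equation*}
(H\Psi)_n=-\Psi_{n-1}-\Psi_{n+1}+S_n\Psi_n,\qquad
S_n=\diag(V_{(n,1)},\ldots,V_{(n,W)})-U_n.
\end{equation*}
We regard $H$ as an operator on the strip $\Z\times\{1,\ldots,W\}$ and call $\{n\}\times\{1,\ldots,W\}$ the $n$-th slice. The $V_x$ are i.i.d.\ real random variables. The $U_n$ form a stationary ergodic sequence of real symmetric matrices, independent of the $V_x$. We assume that $\log^+|V_x|$ and $\log^+\norm{U_n}$ are integrable. In the Anderson model $U_n$ is the adjacency matrix of the path $\{1,\ldots,W\}$.

For $E\in\R$ the transfer matrices
\begin{equation*}
T_N^E=\prod_{k=N}^{1}\begin{bmatrix}S_k-E&-I\\ I&0\end{bmatrix}
\end{equation*}
are symplectic. If $s_1\ge\ldots\ge s_{2W}$ denote singular values, the non-negative Lyapunov exponents are
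\begin{equation}\label{eq:exponents}
\gamma_j^E=\lim_{N\to\infty}\frac1N\,\ex\log s_j(T_N^E),\qquad j=1,\ldots,W;
\end{equation}
see \cite{BL85}. For the Anderson model $\gamma_W^E$ is positive \cite{GM87}, and its inverse bounds the localization length \cite{KLS90}. It is conjectured that $\gamma_W^E\ge cW^{-1}$.

Binder, Goldstein, and Voda \cite{BGV14} proved that $\gamma_1^E+\ldots+\gamma_W^E\ge cW^{-\epsilon}$. They assume a bounded density and a lower bound on the variance of the logarithm of the Dirichlet determinants, which they verify for densities with ``considerable tails''. For $\gamma_W^E$ itself, the best estimate we know of is Bourgain's \cite{Bou13}, of the form $\exp(-W^{1+o(1)})$; see also \cite{BGV13}. Even a polynomial bound is listed as an open problem in \cite{Dro25}. More is known when $S_n$ is a full Gaussian matrix: Drogin \cite{Dro26} obtained $cW^{-1}$ for GOE blocks, and Yin \cite{Yin26} determined the localization scale for GUE blocks. A recent preprint of OpenAI \cite{OAI26} establishes pure point spectrum on $\Z^2$ for uniform potentials, without asserting a rate of decay.

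Our first result gives the correct order of the sum and needs no further hypothesis.

\begin{theorem}\label{thm:sum}
Let $V,V'$ be independent copies of $V_x$ and let $\sigma^2=\ex\min(|V-V'|^2,1)$. Then for all $E\in\R$ and $W\ge1$,
\begin{equation*}
\gamma_1^E+\ldots+\gamma_W^E\ge\frac{\sigma^2W}{5000}.
\end{equation*}
\end{theorem}

Bernoulli potentials are allowed, and the bound is uniform in $E$ and $U_n$. The order in $W$ is optimal, since the sum is at most $CW$ when $V_x$ and $U_n$ are bounded. The factor $\sigma^2$ is of the right order at weak disorder, as the case $U_n=0$ shows \cite{PF92}.

For the smallest exponent we use the following assumptions, with $D\ge1$.
\begin{enumerate}[(A)]
\item We have $\norm{U_n}\le D$, each row of $U_n$ has at most $D$ non-zero entries, and $V_x$ has a lower semicontinuous density $\rho$.
\item The density is locally Lipschitz and $(1+|v|)^2\rho(v)+(1+|v|)^3|\rho'(v)|\le D$ almost everywhere.
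\end{enumerate}
Assumption (A) holds for the Anderson model with any piecewise continuous density, at any strength of the disorder.

\begin{theorem}\label{thm:poly}
Assume (A). There exists $c_0=c_0(\rho,D,|E|)>0$ such that for all $W\ge2$,
\begin{equation*}
\gamma_W^E\ge c_0W^{-2}(\log W)^{-22}.
\end{equation*}
\end{theorem}

\begin{theorem}\label{thm:sharp}
Assume (A) and (B).
\begin{enumerate}[(a)]
\item If $\rho(v)\ge c_1\exp(-|v|^\alpha)$ on $\R$ for some $c_1>0$ and $0<\alpha<1$, then there exists $c_0=c_0(\rho,D,|E|)>0$ such that for all $W\ge1$,
\begin{equation*}
\gamma_W^E\ge c_0W^{-1}.
\end{equation*}
\item For every $\epsilon>0$ there exists $R=R(D,|E|,\epsilon)$ such that if $\rho>0$ on $[-R,R]$, then $\gamma_W^E\ge c_0W^{-1-\epsilon}$ for all $W\ge 1$, with $c_0=c_0(\rho,D,|E|,\epsilon)>0$.
\end{enumerate}
\end{theorem}

Part (a) proves the conjecture for Cauchy and Student potentials, among others, at every coupling. We do not prove it for all potentials. For the Gaussian we miss it by a factor $W^{o(1)}$, and for the uniform distribution by a factor $W(\log W)^{22}$. For singular distributions we have no bound on $\gamma_W^E$.

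Theorem \ref{thm:sum} is proved by averaging a unitary representation of the symplectic group. This method goes back to Furstenberg \cite{Fur63}, and Shubin, Vakilian, and Wolff \cite{SVW98} made it quantitative for $W=1$. The point here is that, in a suitable representation, the average over two steps is a tensor product over the $W$ rows, up to unitary factors.

The other two theorems come from estimates for a conductance. A \emph{box} is a union of finitely many consecutive slices. A complex potential $z$ on a box is \emph{admissible} if $\Im z\le0$ everywhere and $z=-i$ on the first slice. Let $G$ be the inverse of the Dirichlet restriction of $H-E$ to the box, with $V$ replaced by $z$, and let $\Gamma_x=-\Im z_x$. Suppose that the box contains the slices $0,\ldots,N+1$ and that $z=V$ on the slices $1,\ldots,N$. We put
\begin{equation*}
g=\sum_{x=(n,j),\ n\le0}\ \ \sum_{y=(n',j'),\ n'>N}\Gamma_x\Gamma_y|G_{xy}|^2,
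\qquad g_N=\sup\ex g.
\end{equation*}
The supremum is over all \emph{environments}. An environment is a deterministic choice of the box, of the admissible potential outside the slices $1,\ldots,N$, and of matrices $U_n$ as in (A). The following criterion has a threshold that does not depend on $W$.

\begin{theorem}\label{thm:criterion}
Assume (A). There exist an absolute constant $c_*>0$ and $C_0=C_0(\rho,D,|E|)$ such that $g_N\le c_*$ implies $\gamma_W^E\ge(N+C_0W)^{-1}$.
\end{theorem}

We verify the criterion in two ways.

\begin{theorem}\label{thm:general}
Assume (A). There exists $C_0=C_0(\rho,D,|E|)$ such that for every $W\ge C_0$ we have $g_N\le c_*$ for some $N\le C_0W^2(\log W)^{22}$.
\end{theorem}

\begin{theorem}\label{thm:ohm}
Assume (A) and (B). Let $0<\lambda_0\le1$ and let $R:(0,\lambda_0]\to[1,\infty)$ be a continuous function such that $\rho\ge t$ on $[-2R(t),2R(t)]$ for each $t$. Then, with $C_1=C_1(D,|E|)$, for all $N\ge5$ and $0<\lambda\le\lambda_0$,
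\begin{equation*}
g_N\le\frac{C_1W}{N}\exp\left(\frac{C_1}{\lambda_0}+C_1\int_\lambda^{\lambda_0}\frac{\log 2R(t)}{R(t)}\,\frac{dt}{t}\right)+\lambda NW^2.
\end{equation*}
\end{theorem}

Theorems \ref{thm:criterion} and \ref{thm:general} rest on one observation. Shifting the potential on $k$ consecutive slices by $(kW)^{-1/2}$ changes its law only moderately, as in the Mermin--Wagner argument. An imaginary shift of the same size makes these slices opaque once $k\gg W$. For Theorem \ref{thm:general} we use this to bound from below the increments of a bounded martingale. The general principle that fluctuations force decay is that of \cite{Sch09,BGV13}.

Theorem \ref{thm:ohm} starts from Lloyd's identity \cite{Llo69}, by which averaging $G$ over a Cauchy potential amounts to adding absorption; see \cite{Sab26} for a martingale form. The energy $Q$ of Section \ref{sec:tails}, Lemma \ref{lem:one-site}, and the idea of removing absorbers by means of truncated Cauchy laws are taken from \cite{OAI26}. That paper also uses shifts of the potential and versions of \eqref{eq:closing} and Lemma \ref{lem:weak}. It controls the truncation error by constructing resonant cells. We use the single site estimate of Lemma \ref{lem:decoupling} instead, which is why we need tails. Everything we borrow from \cite{OAI26} is proved below.

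Section \ref{sec:sum} proves Theorem \ref{thm:sum} and is independent of the rest. Section \ref{sec:green} collects the common tools. Theorems \ref{thm:criterion}, \ref{thm:general}, and \ref{thm:ohm} are proved in Sections \ref{sec:criterion}, \ref{sec:general}, and \ref{sec:tails}, and they are combined in Section \ref{sec:main}. Unless stated otherwise, the constants $c,C$ and those implied by $\lesssim$ depend only on $\rho$, $D$, and $|E|$. We write $\hs{\cdot}$ for the Hilbert--Schmidt norm and $\kappa(v)=1/(\pi(1+v^2))$ for the Cauchy density.

\section{Lower Bound for the Sum of the Exponents}\label{sec:sum}

For a symplectic $2W\times2W$ matrix $T$ let $\pi(T)\phi=\phi\circ T^{-1}$. This is a unitary representation on $L^2(\R^{2W})$. Put
\begin{equation*}
\mathbf n(S)=\begin{bmatrix}I&S\\0&I\end{bmatrix},\qquad J=\begin{bmatrix}0&-I\\I&0\end{bmatrix},
\end{equation*}
so that the $k$-th factor of $T_N^E$ is $\mathbf n(S_k-E)J$. We begin with the case $W=1$.

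\begin{lemma}\label{lem:gap}
On $L^2(\R^2)$ let $P=\ex\,\pi(\mathbf n(V))$. Then $\norm{P\pi(J)P}\le1-\sigma^2/2304$.
\end{lemma}

\begin{proof}
Let $Y=\{(x,y):|x|<|y|\}$, and let $\phi$ be a unit vector with $\norm{\ind_Y\phi}^2\ge1/2$. Fix $a\ne0$ and let $k=\lceil2/|a|\rceil$. The cones $Y$, $\mathbf n(ka)Y$, and $\mathbf n(-ka)Y$ are disjoint, so the restriction of $\phi$ to one of them has norm at most $3^{-1/2}$. Therefore
\begin{equation*}
2^{-1/2}\le\norm{\ind_Y\phi}\le3^{-1/2}+k\norm{\pi(\mathbf n(a))\phi-\phi}.
\end{equation*}
Since $2^{-1/2}-3^{-1/2}>1/8$ and $k\le3/\min(|a|,1)$, the last norm is at least $\min(|a|,1)/24$. The operator $B=P^*P=PP^*=\ex\,\pi(\mathbf n(V-V'))$ thus satisfies
\begin{equation*}
\langle\phi,(1-B)\phi\rangle=\tfrac12\,\ex\norm{\pi(\mathbf n(V-V'))\phi-\phi}^2\ge\sigma^2/1152.
\end{equation*}
Every unit vector $\phi$ is such that either $\phi$ or $\pi(J)^{-1}\phi$ has at least half of its mass in $Y$. Hence, with $\tilde P=\pi(J)P\pi(J)^{-1}$,
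\begin{equation*}
\|P^*P+\tilde P\tilde P^*\|\le2-\sigma^2/1152.
\end{equation*}
The left side is the squared norm of the map $(\phi,\psi)\mapsto P^*\phi+\tilde P\psi$. So for unit vectors $\phi,\psi$,
\begin{equation*}
\Re\langle\phi,P\tilde P\psi\rangle\le\tfrac14\|P^*\phi+\tilde P\psi\|^2\le1-\sigma^2/2304.\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sum}]
Condition on $(U_n)$ and let $\mathcal V_k=S_k+U_k$ be the diagonal matrix of potentials. Two consecutive factors of $T_N^E$ multiply to
\begin{equation*}
\mathbf n(-U_{k+1}-E)\cdot\mathbf n(\mathcal V_{k+1})J\mathbf n(\mathcal V_k)\cdot\mathbf n(-U_k-E)J.
\end{equation*}
The outer factors are now deterministic. The middle one acts separately, and independently, on the $W$ coordinate planes of $\R^{2W}$. Its average in the representation $\pi$ is therefore the $W$-th tensor power of $P\pi(J)P$. By independence, for even $N$,
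\begin{equation*}
\norm{\ex\,\pi(T_N^E)}\le(1-\sigma^2/2304)^{WN/2}.
\end{equation*}
Let $\phi_0$ be the unit vector proportional to $\exp(-|x|^2/2)$. If $T$ has singular values $e^{\pm t_1},\ldots,e^{\pm t_W}$ with $t_j\ge0$, a Gaussian integral gives
\begin{equation*}
\langle\phi_0,\pi(T)\phi_0\rangle=\prod_j\frac1{\cosh t_j}\ge\exp\Big(-\sum_jt_j\Big).
\end{equation*}
By Jensen's inequality, $\ex\sum_{j\le W}\log s_j(T_N^E)\ge\sigma^2WN/4608$. We conclude by \eqref{eq:exponents}.
\end{proof}

\section{Green's Functions and Absorbing Layers}\label{sec:green}

From now on we assume (A) and fix the matrices $U_n$. All estimates are uniform in them. Let $A$ be the restriction of $H-E-\diag(V)$ to the box, so that $G=(A+z)^{-1}$. We write $x\sim y$ if $x\ne y$ and $A_{xy}\ne0$. The entries of $A$ are bounded, each site has at most $D+2$ neighbors, and $A_{xy}=-1$ for horizontal neighbors. We put
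\begin{equation*}
K=\Gamma^{1/2}G\Gamma^{1/2}.
\end{equation*}
For sets of sites $X,Y$ we denote the corresponding block of $K$ by $K_{XY}$.

\begin{lemma}\label{lem:basic}
Let $z$ be admissible.
\begin{enumerate}[(i)]
\item The matrix $G$ exists and is symmetric, and $\Im G=G^*\Gamma G\ge0$. Consequently $\Im K=K^*K$, the matrix $1+2iK$ is unitary, $\norm K\le1$, and $\sum_y|K_{xy}|^2=\Im K_{xx}\le1$.
\item Let $X$ be the union of the slices up to a given one, and let $Y$ be the rest of the box. Then $\hs{K_{XY}}^2\le W$. Furthermore $K_{XX}=Z'+OO'O^t$, where $O'$ is a $W\times W$ matrix and $Z',O$ depend only on $z|_X$.
\item Let $x$ lie outside the first slice. As a function of $z_x$, either $G_{xx}\equiv0$ or $G_{xx}=(z_x-\Sigma)^{-1}$ with $\Im\Sigma>0$. In particular $\int\Im G_{xx}\,d\Re z_x\le\pi$, and the set of real $z_x$ with $|G_{xx}|>T$ has measure at most $2/T$.
\end{enumerate}
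\end{lemma}

\begin{proof}
(i) If $(A+z)\psi=0$, the imaginary part of $\langle\psi,(A+z)\psi\rangle$ shows that $\psi$ vanishes on the first slice. The equation then makes it vanish on each following slice. The rest follows from $G-G^*=2iG^*\Gamma G$.

(ii) Let $n$ be the last slice of $X$ and let $G'$ be the Green's function of $X$, extended by zero. For $x\in X$,
\begin{equation*}
G_{xy}=G'_{xy}+\sum_jG'_{x,(n,j)}G_{(n+1,j),y}.
\end{equation*}
So $K_{XY}$ has rank at most $W$, and its norm is at most $1$. Using this identity twice, together with the symmetry of $G$, gives the form of $K_{XX}$.

(iii) The form of $G_{xx}$ follows from Cramer's rule. By (i) it has no pole in the closed lower half-plane.
\end{proof}

Next we extract a smooth part from the potential. Let $b$ be the probability density on $(-1,1)$ proportional to $\exp(-1/(1-\xi^2))$. It is even and log-concave. For $\ell>0$ let $\rho_\ell(v)=\inf_{|v'-v|\le\ell}\rho(v')$. Then
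\begin{equation*}
\int\rho_\ell(v-\ell\xi)b(\xi)\,d\xi\le\rho(v),
\end{equation*}
and $\rho_\ell\uparrow\rho$ as $\ell\downarrow0$ by lower semicontinuity. Hence there is $\ell\in(0,1]$ for which we may write
\begin{equation}\label{eq:decomposition}
V_x=V_x'+\ell\chi_x\xi_x,\qquad\pr(\chi_x=0)\le(2e(D+2))^{-4}.
\end{equation}
Here the pairs $(V_x',\chi_x)\in\R\times\{0,1\}$ are i.i.d., and the $\xi_x$ are independent of them and i.i.d.\ with density $b$. We call $x$ \emph{active} if $\chi_x=1$. A bond is active if both its endpoints are.

A \emph{layer} is a union of $k\ge8$ consecutive slices. It is \emph{good} if every path in it from its first slice to its last contains at least $k/4$ active bonds. We have
\begin{equation}\label{eq:good}
\pr(\text{the layer is not good})\le We^{-k}.
\end{equation}
Indeed, if it is not good, some self-avoiding path of $k$ sites starting in its first slice has at least $k/4$ inactive sites. There are at most $W(D+2)^k$ such paths and $2^k$ choices of inactive sites, and \eqref{eq:decomposition} gives the bound.

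The next lemma is an estimate of Combes--Thomas type \cite{CT73}. It does not depend on the real part of the potential.

\begin{lemma}\label{lem:opaque}
Consider a good layer on which $\Gamma_x\ge\tau\chi_x$, where $0<\tau\le1$. Let $\psi$ be a function with values in a Hilbert space such that $(A+z)\psi=0$ on the layer and to its right. Let $\varphi$ be the sum of $\Gamma_x|\psi_x|^2$ over these sites. There is a set $S$ such that
\begin{equation*}
\sum_{x\in S}\Gamma_x|\psi_x|^2+\tau\sum_{x\in S,\ y\notin S,\ x\sim y}\left(|\psi_x|^2+|\psi_y|^2\right)\lesssim e^{-c\tau k}\varphi.
\end{equation*}
The set $S$ is determined by the active bonds of the layer. It contains the last slice of the layer and all sites to its right, and no site to the left of the layer.
\end{lemma}

\begin{proof}
For $x$ in the layer let $d(x)$ be the least number of active bonds on a path in the layer from its first slice to $x$. For integers $0\le m\le k/4$ let $S_m$ consist of the sites with $d\ge m$ and all sites to the right of the layer. Let $\varphi_m=\sum_{S_m}\Gamma_x|\psi_x|^2$.

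Suppose $1\le m\le k/4-1$. A bond leaving $S_m$ is active and joins a site with $d=m$ to a site with $d=m-1$. So the sum of $|\psi_x|^2+|\psi_y|^2$ over these bonds is at most $C\tau^{-1}(\varphi_{m-1}-\varphi_{m+1})$. Taking the imaginary part of $\sum_{x\in S_m}\langle\psi_x,((A+z)\psi)_x\rangle=0$, we get
\begin{equation*}
\varphi_{m+1}\le\varphi_m\le C\tau^{-1}(\varphi_{m-1}-\varphi_{m+1}).
\end{equation*}
Thus $\varphi_{m+1}\le(1+\tau/C)^{-1}\varphi_{m-1}$. We iterate and take $S=S_m$ with $m=\lfloor k/4\rfloor-1$.
\end{proof}

\section{Finite Size Criterion}\label{sec:criterion}

To prove Theorem \ref{thm:criterion} we separate blocks of $N$ slices by absorbing layers, and we remove the absorption one layer at a time. The following bound, a form of \cite[Lemma 3.1]{AENSS06}, shows that each removal costs only a constant.

\begin{lemma}\label{lem:weak}
Let $\norm B\le1$ and let $w$ be uniformly distributed on the unit circle. For any matrices $X,Y$ we have, with an absolute constant $C$,
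\begin{equation*}
\ex\hs{X(1-wB)^{-1}Y}^{1/2}\le C(\hs X\hs Y)^{1/2}.
\end{equation*}
\end{lemma}

\begin{proof}
For a unit vector $u$ the function $F(w)=\langle u,(1-wB)^{-1}u\rangle$ has positive real part in the disk, and $F(0)=1$. Hence $|F|^{1/2}\le\sqrt2\,\Re F^{1/2}$, and so $\ex|F|^{1/2}\le\sqrt2$. By polarization and homogeneity,
\begin{equation*}
\ex|\langle u,(1-wB)^{-1}v\rangle|^{1/2}\le C(|u||v|)^{1/2}
\end{equation*}
for all $u,v$. Apply this to $u=X^*\eta$ and $v=Y\eta'$, where $\eta,\eta'$ are independent standard complex Gaussian vectors, and average. It remains to note that $\ex|X^*\eta|^{1/2}\le\hs X^{1/2}$, and that $\ex|\langle\eta,M\eta'\rangle|^{1/2}\ge c\hs M^{1/2}$ for every matrix $M$. The latter follows from H\"older's inequality and $\ex|\langle\eta,M\eta'\rangle|^4\le4\hs M^4$.
\end{proof}

We now define the absorbing version of a layer with $k$ slices. If it has no active site we leave it unchanged. Otherwise let $s$ be the mean of $\xi_x$ over its active sites, and let $\xi_x^\circ=\xi_x-s$. Given $V'$, $\chi$, and $\xi^\circ$, the variable $s$ has a log-concave density $p(s)$ proportional to $\prod_{x\text{ active}}b(\xi_x^\circ+s)$. Let $s_*$ be its maximum point and put $\tau_*=1/p(s_*)$. The \emph{absorbing potential} on the layer is
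\begin{equation*}
z_x=V_x'+\ell\chi_x(\xi_x^\circ+s_*-i\tau_*).
\end{equation*}
It does not depend on $s$. With $y=(s-s_*)/\tau_*$ we have $V_x=z_x+(y+i)\Gamma_x$.

\begin{lemma}\label{lem:line}
The conditional density of $y$ is at most $C\kappa(y)$, with $C$ absolute. Furthermore $\ex\,\tau_*^{-1}\le C\sqrt{kW}$, where we set $\tau_*=1$ if there is no active site.
\end{lemma}

\begin{proof}
Since $p$ is unimodal and has integral $1$, we have $p(s_*\pm e\tau_*)\le p(s_*)/e$. By log-concavity the density of $y$ is then at most $\exp(1-|y|/e)$. Next,
\begin{equation*}
\tau_*^{-1}\le\int|p'|=\ex\Big(\Big|\sum_{x\text{ active}}(\log b)'(\xi_x)\Big|\ \Big|\ V',\chi,\xi^\circ\Big).
\end{equation*}
Given $\chi$, the terms of the sum are independent and centered, with finite variance. There are at most $kW$ of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Let $k=C_0W$, with $C_0$ a large integer, and let $N'=J(k+N)$. Divide the slices $1,\ldots,N'$ into consecutive pieces $L_1,B_1,\ldots,L_J,B_J$. Each $L_j$ is a layer of $k$ slices and each $B_j$ has $N$ slices. Add the slices $0$ and $N'+1$, with potential $-i$.

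For $1\le j\le J+1$, \emph{state $j$} is the system in which $L_j,\ldots,L_J$ carry their absorbing potentials and the other pieces carry $V$. Let $X_j$ be the Hilbert--Schmidt norm of the block of $K$ between slice $0$ and the rest of the box in state $j$. We have $X_1\le\sqrt W$.

Let $j\le J$ and let $K$ refer to state $j$. Write $O$ for slice $0$, $L$ for $L_j$, and $Y$ for the part of the box to the right of $L$. To pass to state $j+1$ we add $(y+i)\Gamma$ to the potential on $L$. Put $w=(y+i)/(y-i)$ and $B=1+2iK_{LL}$, so that $\norm B\le1$. The resolvent identity shows that $K_{OY}$ is replaced by
\begin{equation}\label{eq:closing}
K_{OY}-(y+i)K_{OL}\big(1+(y+i)K_{LL}\big)^{-1}K_{LY}
=K_{OY}+2iwK_{OL}(1-wB)^{-1}K_{LY}.
\end{equation}
The Hilbert--Schmidt norm of this matrix is $X_{j+1}$. Also $X_j^2=\hs{K_{OL}}^2+\hs{K_{OY}}^2$. Given everything except $y$, the density of $w$ on the circle is bounded, by Lemma \ref{lem:line}. So Lemma \ref{lem:weak} yields
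\begin{equation}\label{eq:ratio}
\ex\left(\frac{X_{j+1}}{X_j}\right)^{1/2}\le\ex\left(\frac{\hs{K_{OY}}}{X_j}\right)^{1/2}+C\,\ex\hs{K_{LY}}^{1/2},
\end{equation}
with $C$ absolute. (The last paragraph of the proof applies in every state and shows that $X_j>0$.)

The ratio $\hs{K_{OY}}/X_j$ is at most $1$. By \eqref{eq:good} and Lemma \ref{lem:line}, with probability at least $9/10$ the layer is good and $k\min(1,\ell\tau_*)\ge c\sqrt{C_0}$. On this event we apply Lemma \ref{lem:opaque} to $\psi_x=(G_{xx'})_{x'\in O}$ and find that the ratio is at most $C\exp(-c\sqrt{C_0})$. For large $C_0$ the first term on the right of \eqref{eq:ratio} is therefore at most $1/4$.

The potential on $B_j$ is independent of the rest of state $j$, so $\ex\hs{K_{LY}}^2\le g_N$. The second term is thus at most $Cc_*^{1/4}$, which is at most $1/4$ for small $c_*$. By Jensen's inequality,
\begin{equation*}
\ex\log X_{J+1}\le\log\sqrt W-2J\log2.
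\end{equation*}

Finally we return to the transfer matrix. Given $\Psi_0\in\CC^W$, define $\Psi_1,\ldots,\Psi_{N'+1}$ by solving $(A+z)\Psi=0$ on the slices $0,\ldots,N'$ in state $J+1$. Then $u=(A+z)\Psi$ is supported on the last slice and $\Psi=Gu$. Hence
\begin{equation*}
|(\Psi_1,\Psi_0)|\lesssim|\Psi_0|\le X_{J+1}|u|\lesssim X_{J+1}|(\Psi_{N'+1},\Psi_{N'})|=X_{J+1}|T_{N'}^E(\Psi_1,\Psi_0)|.
\end{equation*}
The vectors $(\Psi_1,\Psi_0)$ fill a subspace of dimension $W$. By the min-max principle, $s_W(T_{N'}^E)\gtrsim1/X_{J+1}$. Letting $J\to\infty$ in \eqref{eq:exponents} we get $\gamma_W^E\ge2\log2/(N+k)$.
\end{proof}

\section{Conductance Estimate for General Densities}\label{sec:general}

In this section we prove Theorem \ref{thm:general}. We assume that $W$ is large and set
\begin{equation*}
L=\log W,\qquad k=\lceil WL^{20}\rceil,\qquad s_0=(kW)^{-1/2}L^{-6},\qquad\tau=\ell s_0L^{-2}.
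\end{equation*}
Note that $\tau k$ is comparable to $L^2$.

Let $N=Jk$ and fix an environment. Let $X$ be the union of the slices $n\le0$ and let $Z=K_{XX}$. By Lemma \ref{lem:basic}, $Z$ lies in a fixed closed convex set of matrices on which $\norm{Z-i/2}\le1/2$ and on which differences have rank at most $W$. On this set we define
\begin{equation*}
\Phi(Z)=\Tr(\Im Z-Z^*Z)=\tfrac14|X|-\hs{Z-i/2}^2\ge0.
\end{equation*}
Any two of its elements satisfy $\norm{Z-\tilde Z}\le1$ and $\norm{Z+\tilde Z-i}\le1$. Hence
\begin{equation}\label{eq:Phi}
\|Z-\tilde Z\|_2^2\le W,\qquad|\Phi(Z)-\Phi(\tilde Z)|\le\sqrt W\,\|Z-\tilde Z\|_2.
\end{equation}
For every admissible potential, $\Phi(K_{XX})=\sum_{x\in X,\,y\notin X}|K_{xy}|^2$. In particular $\Phi(Z)=g$.

Let $Z_j$ be the conditional expectation of $Z$ given the potentials on the slices $1,\ldots,jk$, and let $u_j=\ex\,\Phi(Z_j)$. Since $Z_j$ is a martingale,
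\begin{equation*}
u_j-u_{j+1}=\ex\hs{Z_{j+1}-Z_j}^2,\qquad u_J=\ex g.
\end{equation*}
Fix $j<J$ and consider the layer formed by the slices $jk+1,\ldots,(j+1)k$. Let $Z^a$ be the matrix $K_{XX}$ of the system that ends with this layer and has the potential $V_x-i\tau\chi_x$ on it. We first show that a small increment forces $Z^a$ to be close to $Z_j$.

\begin{lemma}\label{lem:continuation}
We have $\ex\hs{Z^a-Z_j}^2\lesssim u_j-u_{j+1}+W^{-10}$.
\end{lemma}

\begin{proof}
Write $Z_{j+1}=h(V)$, where we display only the dependence on the potential in the layer. Averaging $K_{XX}$ over the later slices defines $h$ for complex potentials too. The function
\begin{equation*}
F(\zeta)=h(V+\ell\zeta\chi)-Z_j
\end{equation*}
is holomorphic for $\Im\zeta<0$ and continuous up to the real line, and $\hs F^2\le W$.

\emph{Real shifts.} Let $\Omega$ be the event that $1-\xi_x^2\ge L^{-2}$ for all $x$ in the layer and that $|\sum_x(\log b)'(\xi_x)|\le\frac12\sqrt{kW}L^6$. The first condition fails with probability at most $CkWe^{-L^2}$. When it holds we have $|(\log b)'(\xi_x)|\le2L^4$, and these variables have independent symmetric signs. By Hoeffding's inequality, $\pr(\Omega^c)\le W^{-11}$.

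On $\Omega$ we have $|(\log b)''|\lesssim L^6$ within distance $s_0$ of each $\xi_x$. By Taylor's formula, $\prod b(\xi_x)\le e\prod b(\xi_x+s)$ on $\Omega$ for $|s|\le s_0$. A change of variables gives
\begin{equation}\label{eq:real-shift}
\ex\hs{F(s)}^2\le e\,\ex\hs{F(0)}^2+W^{-10},\qquad|s|\le s_0.
\end{equation}

\emph{The imaginary shift.} Let $\eta=W^{-10}$ and $\zeta_0=-i\tau/\ell$. The function $\log(\hs F^2+\eta)$ is bounded and subharmonic. Seen from $\zeta_0$, the set $|s|>s_0$ has harmonic measure at most $L^{-2}$. Let $m$ be the harmonic measure conditioned on $[-s_0,s_0]$. By Jensen's inequality,
\begin{equation*}
\log\left(\hs{F(\zeta_0)}^2+\eta\right)\le\log\int\left(\hs{F(s)}^2+\eta\right)dm(s)+L^{-2}\log\frac{W+\eta}{\eta}.
\end{equation*}
The last term is at most $1$. Together with \eqref{eq:real-shift}, this gives
\begin{equation}\label{eq:imaginary-shift}
\ex\hs{h(V-i\tau\chi)-Z_j}^2\lesssim u_j-u_{j+1}+W^{-10}.
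\end{equation}

\emph{Removing the later slices.} Suppose the layer is good. Let $\tilde Z$ be the matrix $K_{XX}$ of the whole box, with potential $V-i\tau\chi$ on the layer and any admissible potential to its right. Let $\tilde\psi$ and $\psi$ be the matrices $G\Gamma^{1/2}\ind_X$ of the whole box and of the box ending with the layer. We extend $\psi$ by zero.

Let $\Theta$ be the indicator of the complement of the set $S$ from Lemma \ref{lem:opaque}. Then $\Theta(A+z)\psi=\Theta(A+z)\tilde\psi=\Gamma^{1/2}\ind_X$. By symmetry,
\begin{equation*}
\tilde Z-Z^a=\psi^t[A,\Theta]\tilde\psi.
\end{equation*}
The commutator is supported on the bonds leaving $S$. We apply Lemma \ref{lem:opaque} to the rows of $\psi$ and of $\tilde\psi$, with $\varphi\le W$ by Lemma \ref{lem:basic} (ii). This gives
\begin{equation*}
\|\tilde Z-Z^a\|_2\lesssim\tau^{-1}e^{-c\tau k}W\le W^{-5}.
\end{equation*}
Averaging over the later slices, we get the same bound for $h(V-i\tau\chi)-Z^a$. If the layer is not good we use \eqref{eq:good} and \eqref{eq:Phi}. The lemma now follows from \eqref{eq:imaginary-shift}.
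\end{proof}

On the other hand, $Z^a$ must fluctuate if the layer absorbs.

\begin{lemma}\label{lem:variance}
We have $(\ex\,\Phi(Z^a))^2\lesssim kW\tau\,\ex\hs{Z^a-Z_j}^2$.
\end{lemma}

\begin{proof}
Here $G$ refers to the system defining $Z^a$, all sums run over the active sites of the layer, and $\partial_x=\partial/\partial\xi_x$. Put
\begin{equation*}
\psi_x=(\Gamma_{x'}^{1/2}G_{x'x})_{x'\in X},\qquad I_x=\tau+\Im G_{xx},\qquad\nu_x=|\psi_x|/\sqrt{I_x}.
\end{equation*}
Then $\Phi(Z^a)=\tau\sum_x|\psi_x|^2$. We also have
\begin{equation*}
\partial_xZ^a=-\ell\psi_x\psi_x^t,\qquad\partial_y\psi_x=-\ell G_{xy}\psi_y,\qquad\partial_yI_x=-\ell\Im(G_{xy}^2).
\end{equation*}
Since $\Im G\ge0$ we have $|\Im G_{xy}|\le\sqrt{I_xI_y}$, and so $|\partial_yI_x|\le2|G_{xy}|\sqrt{I_xI_y}$. It follows that the matrices $Y_x=\psi_x\psi_x^t/I_x$ satisfy
\begin{equation*}
\hs{\partial_yY_x}\le2|G_{xy}|\sqrt{I_y/I_x}\,(\nu_x\nu_y+\nu_x^2).
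\end{equation*}
In particular,
\begin{equation}\label{eq:cross}
\hs{\partial_yY_x}\hs{\partial_xY_y}\lesssim|G_{xy}|^2(\nu_x^4+\nu_y^4).
\end{equation}

We integrate by parts with the weight $a(\xi)=(1-\xi^2)^2$. Write $a_x=a(\xi_x)$ and $\mathcal D_x=a_x\partial_x$. The adjoint of $\mathcal D_x$ for the density $b$ is $\mathcal D_x^*=-\mathcal D_x+q(\xi_x)$, where $q=-(ab)'/b$ is a polynomial. So $[\mathcal D_x,\mathcal D_x^*]=a_xq'(\xi_x)$, and operators at different sites commute. With the inner product $\langle Y,Y'\rangle=\Re\Tr Y^*Y'$ we get
\begin{equation*}
\ex\Big\|\sum_x\mathcal D_x^*Y_x\Big\|_2^2=\ex\sum_{x,y}\langle\mathcal D_yY_x,\mathcal D_xY_y\rangle+\ex\sum_xa_xq'(\xi_x)\nu_x^4.
\end{equation*}
Let $\mathcal S=\ex\sum_xa_x\nu_x^4I_x$. We have $I_x\ge\tau$, and $\tau\sum_y|G_{xy}|^2\le I_x$ by Lemma \ref{lem:basic} (i). By \eqref{eq:cross} the right side above is at most $C\mathcal S/\tau$. Since $Z_j$ does not depend on the layer,
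\begin{equation*}
\ell\mathcal S=-\ex\sum_x\langle\mathcal D_xZ^a,Y_x\rangle=-\ex\Big\langle Z^a-Z_j,\sum_x\mathcal D_x^*Y_x\Big\rangle
\lesssim\left(\ex\hs{Z^a-Z_j}^2\right)^{1/2}(\mathcal S/\tau)^{1/2}.
\end{equation*}
Thus $\mathcal S\lesssim\tau^{-1}\ex\hs{Z^a-Z_j}^2$.

Finally, $b/a$ is bounded, so Lemma \ref{lem:basic} (iii) gives $\ex\sum_xI_x/a_x\lesssim kW$. By the Cauchy--Schwarz inequality,
\begin{equation*}
(\ex\,\Phi(Z^a))^2\le\tau^2\mathcal S\;\ex\sum_xI_x/a_x\lesssim kW\tau\,\ex\hs{Z^a-Z_j}^2.\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
By \eqref{eq:Phi} we have $u_j\le\ex\,\Phi(Z^a)+(W\,\ex\hs{Z^a-Z_j}^2)^{1/2}$. Since $kW\tau\lesssim WL^2$, the two lemmas give
\begin{equation*}
u_j^2\lesssim WL^2\left(u_j-u_{j+1}+W^{-10}\right).
\end{equation*}
Suppose that $u_J>c_*$. Then $u_j>c_*$ for all $j$, and for large $W$ the term $W^{-10}$ can be absorbed on the left. So
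\begin{equation*}
\frac1{u_{j+1}}-\frac1{u_j}\ge\frac{u_j-u_{j+1}}{u_j^2}\ge\frac c{WL^2}.
\end{equation*}
Summing over $j$ we get $J\le CWL^2$, with $C$ independent of the environment. Hence $g_{Jk}\le c_*$ for $J=\lfloor CWL^2\rfloor+1$.
\end{proof}

\section{Conductance Estimate for Densities with Tails}\label{sec:tails}

In this section we prove Theorem \ref{thm:ohm}. Here the constants depend only on $D$ and $|E|$.

Fix an environment and let $\Lambda$ be the union of the slices $2,\ldots,N-1$. The potentials on the slices $1$ and $N$ keep the density $\rho$. On $\Lambda$ we take $z_x$ to be i.i.d.\ with a law of the form
\begin{equation}\label{eq:law}
\mu=p\,\delta_{-i}+\tilde\rho(v)\,dv,\qquad p>0,\quad0\le\tilde\rho\le\rho.
\end{equation}
We will deform $\mu$ from $\delta_{-i}$ to a law close to $\rho$.

Let $f_x$ be $0$ on the slices $n\le2$, let it be $1$ on the slices $n\ge N-1$, and let it be linear in $n$ in between. Define
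\begin{equation*}
Q=\sum_{x,y}|K_{xy}|^2(f_x-f_y)^2\ge2g.
\end{equation*}
If $\mu=\delta_{-i}$, then $[A,f]$ is supported on sites where $\Gamma=1$. So $[f,K]=K[A,f]K$, and
\begin{equation}\label{eq:initial}
Q=\hs{[f,K]}^2\le\hs{[A,f]}^2\lesssim W/N.
\end{equation}

For $x\in\Lambda$ we write $Q_x(\zeta)$ for the value of $Q$ when $z_x=\zeta$. The following quantities are computed with $z_x=-i$, so they are functions of the other potentials:
\begin{equation*}
M_x=\sum_y|K_{xy}|^2(f_y-f_x)^2,\qquad r_x=|G_{xx}|^{-1},\qquad\theta_x(v)=\frac{v+i}{1+(v+i)G_{xx}}.
\end{equation*}
By independence,
\begin{equation}\label{eq:energy}
\ex Q\ge p\sum_{x\in\Lambda}\ex M_x.
\end{equation}
If $G_{xx}=0$, then $K_{xy}=0$ for all $y$. In that case $M_x=0$ and $Q_x$ is constant, so we may disregard it.

\begin{lemma}[\cite{OAI26}]\label{lem:one-site}
There is $\beta_x\in\CC$ with $|\beta_x|\le6M_x$ such that $Q_x(v)-Q_x(-i)\le\Re(\beta_x\theta_x(v))$ for all real $v$.
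\end{lemma}

\begin{proof}
Let $F=\diag(f-f_x)$. By Lemma \ref{lem:basic} (i),
\begin{equation*}
Q=2\Tr(F^2\Im K)-2\Tr(FKFK^*).
\end{equation*}
This does not involve the row or the column of $x$. Let $K$ correspond to $z_x=-i$, and let $u$ be its column at $x$. Changing $z_x$ to $v$ subtracts $\theta uu^t$ from the remaining entries, where $\theta=\theta_x(v)$. Therefore
\begin{equation*}
Q_x(v)-Q_x(-i)=-2\Im(\theta u^tF^2u)+4\Re(\theta u^tFK^*Fu)-2|\theta|^2(u^*Fu)^2.
\end{equation*}
The last term is not positive, $|Fu|^2=M_x$, and $\norm K\le1$.
\end{proof}

The Cauchy average of $\theta_x$ vanishes. We need to know what is left when the Cauchy law is truncated.

\begin{lemma}\label{lem:integral}
We have $\int\theta_x\kappa\,dv=0$. Let $h$ be locally Lipschitz with $|h|+(1+|v|)|h'|\le1$, and let $R\ge1$. Suppose that either $R=1$ or $h=0$ on $[-R,R]$. Then
\begin{equation*}
\Big|\int h\,\theta_x\kappa\,dv\Big|\lesssim\log(1+r_x/R).
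\end{equation*}
\end{lemma}

\begin{proof}
With $\Sigma$ as in Lemma \ref{lem:basic} (iii), we have $r:=r_x=|\Sigma+i|\ge\max(1,|\Sigma|)$ and
\begin{equation*}
\theta_x(v)\kappa(v)=-\frac{\Sigma+i}{\pi(v-i)(v-\Sigma)}.
\end{equation*}
Both poles lie in the upper half-plane, which gives the first claim.

The range $|v|\ge2r$ contributes $O(\min(1,r/R))$. If $r\le R/2$ there is nothing else, so assume $r>R/2$. The part of $[-2r,2r]$ on which $|v-\Sigma|\ge r/4$ contributes at most
\begin{equation*}
C\int_{-2r}^{2r}\frac{|h(v)|}{1+|v|}\,dv\lesssim\log(1+r/R).
\end{equation*}
The remaining part $\mathcal I$ is empty or an interval centered at $\Re\Sigma$. On it we have $1+|v|\gtrsim r$. So $h(v)/(v-i)$ is $O(r^{-1})$ there, and its derivative is $O(r^{-2})$. We subtract the value of this function at the center and use $|\int_{\mathcal I}dv/(v-\Sigma)|\le\pi$. This shows that $\mathcal I$ contributes $O(1)$.
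\end{proof}

The error is thus small unless $r_x$ is large. The main step is to show that large values of $r_x$ remain rare when they are weighted by $M_x$.

\begin{lemma}\label{lem:decoupling}
Let $x\in\Lambda$ and let $\mathcal C$ consist of $x$ and its neighbors. For all $T>0$,
\begin{equation*}
\ex\left(M_x\ind_{r_x>T}\right)\lesssim\min(1,T^{-1})\Big(N^{-2}+\sum_{y\in\mathcal C\cap\Lambda}\ex M_y\Big).
\end{equation*}
\end{lemma}

\begin{proof}
We may assume that $T$ is large. Condition on the potential outside $\mathcal C$. For any values of $z$ on $\mathcal C$ define the vectors
\begin{equation*}
\psi_y=\left(\Gamma_j^{1/2}(f_j-f_x)G_{jy}\right)_{j\notin\mathcal C}.
\end{equation*}
The source $(A+z)\psi$ vanishes on $\mathcal C$ and does not depend on $z|_{\mathcal C}$. Let $G^\sharp,\psi^\sharp$ correspond to $z=-i$ on all of $\mathcal C$, and put $\mathcal E=\sum_{y\in\mathcal C}|\psi_y^\sharp|^2$. By the resolvent identity,
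\begin{equation}\label{eq:compare}
\psi=\psi^\sharp-G(z+i)\ind_{\mathcal C}\psi^\sharp,\qquad\psi^\sharp=\psi+G^\sharp(z+i)\ind_{\mathcal C}\psi.
\end{equation}
We will bound the left side of the lemma by $\mathcal E$, and then $\mathcal E$ by the right side.

Let $z_x=-i$ and suppose that $|G_{xx}|<1/T$. From $G_{xx}(A_{xx}-i)+\sum_{y\sim x}G_{xy}A_{yx}=1$ we get $\sum_{y\sim x}|G_{xy}|\gtrsim1$. The first identity in \eqref{eq:compare} then gives
\begin{equation*}
|\psi_x|^2\lesssim\mathcal E\sum_{y\sim x}(1+|z_y|^2)|G_{xy}|^2.
\end{equation*}
The sites of $\mathcal C$ contribute at most $CN^{-2}\Im G_{xx}$ to $M_x$, so $M_x\le|\psi_x|^2+CN^{-2}/T$.

We average the term with index $y$ over $z_y$. If $z_y=-i$, then $|G_{xy}|^2\le\Im G_{xx}\le1/T$. The real values $z_y=v$ have density at most $D/(1+v^2)$. As $v$ runs over $\R$, the point $G_{xx}$ is constant or runs once along a circle, with speed $|G_{xy}|^2$. The part of a circle inside a disk of radius $1/T$ has length at most $2\pi/T$. Hence
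\begin{equation}\label{eq:upper}
\ex\left(M_x\ind_{r_x>T}\right)\lesssim T^{-1}(\ex\,\mathcal E+N^{-2}).
\end{equation}

Now sample all of $z|_{\mathcal C}$ from its law. By (B) and Lemma \ref{lem:basic}, there is a constant $T_1$ such that the event
\begin{equation*}
\Omega=\{|z_y|\le T_1\text{ and }|G_{yy}|\le T_1\text{ for all }y\in\mathcal C\}
\end{equation*}
has conditional probability at least $1/2$. The restriction of $G^\sharp$ to $\mathcal C$ has norm at most $1$. So on $\Omega$ the second identity in \eqref{eq:compare} gives $\mathcal E\lesssim\sum_{y\in\mathcal C}|\psi_y|^2$.

At most one site of $\mathcal C$ lies outside $\Lambda$, and it is a horizontal neighbor of $x$. The equation $((A+z)\psi)_x=0$ bounds $\psi$ at this site by its values at the others. For $y\in\mathcal C\cap\Lambda$ let $\psi^{(y)}$ be obtained by changing $z_y$ to $-i$. Then
\begin{equation*}
\psi_y=\left(1-(z_y+i)G_{yy}\right)\psi_y^{(y)},\qquad|\psi_y^{(y)}|^2\le2M_y+2(f_x-f_y)^2.
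\end{equation*}
So on $\Omega$ we have $\mathcal E\lesssim N^{-2}+\sum_{y\in\mathcal C\cap\Lambda}M_y$. Since $\mathcal E$ does not depend on $z|_{\mathcal C}$, it follows that
\begin{equation*}
\ex\,\mathcal E\lesssim N^{-2}+\sum_{y\in\mathcal C\cap\Lambda}\ex M_y.
\end{equation*}
With \eqref{eq:upper} this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ohm}]
Put $q(\mu)=\ex Q+W/N$. Consider a path $\mu_t$ of laws of the form \eqref{eq:law} such that
\begin{equation*}
\frac{d\mu_t}{dt}=\int(\delta_{-i}-\delta_v)\,w_t(v)\kappa(v)\,dv,\qquad w_t\ge0.
\end{equation*}
Suppose that $w_t$ differs by a constant from a bounded multiple of a function $h$ as in Lemma \ref{lem:integral}, with parameter $R$. Lemmas \ref{lem:one-site} and \ref{lem:integral} give
\begin{equation*}
-\frac{dq}{dt}=\sum_{x\in\Lambda}\ex\int\left(Q_x(v)-Q_x(-i)\right)w_t\kappa\,dv\lesssim\sum_{x\in\Lambda}\ex\left(M_x\log(1+r_x/R)\right).
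\end{equation*}
We write $\log(1+r/R)=\int_0^rdT/(R+T)$ and apply Lemma \ref{lem:decoupling} and \eqref{eq:energy}. Since $|\Lambda|N^{-2}\le W/N$, we obtain
\begin{equation}\label{eq:differential}
-\frac d{dt}\log q(\mu_t)\lesssim\frac{\log2R}{R}\cdot\frac1{\mu_t(\{-i\})}.
\end{equation}

We use two such paths. Fix a smooth function $0\le\phi\le1$ that equals $1$ on $[-1,1]$ and vanishes outside $(-2,2)$. For $0<t\le\lambda_0$ let
\begin{equation*}
H_t(v)=\int_0^t\phi(v/R(t'))\,dt',\qquad p_t=\int H_t\kappa\,dv,\qquad\mu_t=p_t\delta_{-i}+(\rho-H_t\kappa)\,dv.
\end{equation*}
If $\phi(v/R(t'))\ne0$, then $t'\le\rho(v)$. Hence $H_t\le\rho$, and $\mu_t$ is a law of the form \eqref{eq:law}. We also have $t/2\le p_t\le t$. For this path $w_t(v)=\phi(v/R(t))$, and $w_t-1$ vanishes on $[-R(t),R(t)]$. By \eqref{eq:differential},
\begin{equation*}
q(\mu_\lambda)\le q(\mu_{\lambda_0})\exp\left(C\int_\lambda^{\lambda_0}\frac{\log2R(t)}{R(t)}\,\frac{dt}t\right).
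\end{equation*}

The second path is $(1-t)\mu_{\lambda_0}+t\delta_{-i}$, for $0\le t\le1$. Its weight is $w=\rho/\kappa-H_{\lambda_0}$, and (B) gives $|w|+(1+|v|)|w'|\lesssim1$. Its atom has mass at least $\lambda_0/2$. By \eqref{eq:differential} with $R=1$ and by \eqref{eq:initial},
\begin{equation*}
q(\mu_{\lambda_0})\le e^{C/\lambda_0}q(\delta_{-i})\lesssim e^{C/\lambda_0}W/N.
\end{equation*}

Finally, the products over $\Lambda$ of $\mu_\lambda$ and of $\rho\,dv$ differ by at most $\lambda NW$ in total variation. Also $g\le W$ by Lemma \ref{lem:basic} (ii). So for the original potential we have $\ex g\le q(\mu_\lambda)+\lambda NW^2$, uniformly in the environment.
\end{proof}

\section{Proof of the Main Results}\label{sec:main}

It remains to prove Theorems \ref{thm:poly} and \ref{thm:sharp}, and it suffices to do so for large $W$. Indeed, we can widen the strip by adding rows and replacing $U_n$ with $U_n\oplus0$. This preserves (A) and (B). The new transfer matrix is a direct sum containing the old one, so the smallest non-negative exponent does not increase.

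\begin{proof}[Proof of Theorem \ref{thm:poly}]
Apply Theorem \ref{thm:criterion} with the length $N$ provided by Theorem \ref{thm:general}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
We use Theorem \ref{thm:ohm} with $\lambda=W^{-5}$. The term $\lambda NW^2$ is then at most $1/W$ whenever $N\le W^2$.

(a) Take $R(t)=\frac12(\log(c_1/t))^{1/\alpha}$, and take $\lambda_0\le1$ so small that $R(\lambda_0)\ge1$. After the substitution $y=\log(c_1/t)$, the integral in Theorem \ref{thm:ohm} is at most a constant multiple of $\int_1^\infty y^{-1/\alpha}\log y\,dy$. This is finite because $\alpha<1$. So $g_N\le CW/N+1/W$ for $5\le N\le W^2$. Hence $g_N\le c_*$ for some $N\le C'W$, and Theorem \ref{thm:criterion} gives the claim.

(b) We may assume $\epsilon<1$. Choose $R\ge2$ such that $10C_1(\log R)/R\le\epsilon/2$. Take $R(t)=R/2$ and $\lambda_0=\min(1,\min_{[-R,R]}\rho)$. Then $g_N\le CW^{1+\epsilon/2}/N+1/W$ for $5\le N\le W^2$. For $N=\lceil W^{1+\epsilon}\rceil$ and large $W$ this is at most $c_*$, and we apply Theorem \ref{thm:criterion} again.
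\end{proof}

\begin{thebibliography}{AENSS06}

\bibitem[AENSS06]{AENSS06}
M.~Aizenman, A.~Elgart, S.~Naboko, J.~H. Schenker, and G.~Stolz.
Moment analysis for localization in random Schr\"odinger operators.
\emph{Invent. Math.} 163 (2006).

\bibitem[BGV13]{BGV13}
I.~Binder, M.~Goldstein, and M.~Voda.
On fluctuations and localization length for the Anderson model on a strip.
arXiv:1310.0514.

\bibitem[BGV14]{BGV14}
I.~Binder, M.~Goldstein, and M.~Voda.
On the sum of the non-negative Lyapunov exponents for some cocycles related to the Anderson model.
arXiv:1408.0538.

\bibitem[BL85]{BL85}
P.~Bougerol and J.~Lacroix.
\emph{Products of Random Matrices with Applications to Schr\"odinger Operators}.
Birkh\"auser, 1985.

\bibitem[Bou13]{Bou13}
J.~Bourgain.
A lower bound for the Lyapounov exponents of the random Schr\"odinger operator on a strip.
arXiv:1305.0176.

\bibitem[CT73]{CT73}
J.~M. Combes and L.~Thomas.
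Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators.
\emph{Comm. Math. Phys.} 34 (1973).

\bibitem[Dro25]{Dro25}
R.~Drogin.
Localization of one-dimensional random band matrices.
arXiv:2508.05802.

\bibitem[Dro26]{Dro26}
R.~Drogin.
Quantitative Furstenberg theory for large random matrices.
arXiv:2608.22543.

\bibitem[Fur63]{Fur63}
H.~Furstenberg.
Noncommuting random products.
\emph{Trans. Amer. Math. Soc.} 108 (1963).

\bibitem[GM87]{GM87}
I.~Ya. Goldsheid and G.~A. Margulis.
A condition for simplicity of the spectrum of Lyapunov exponents.
\emph{Dokl. Akad. Nauk SSSR} 293 (1987).

\bibitem[KLS90]{KLS90}
A.~Klein, J.~Lacroix, and A.~Speis.
Localization for the Anderson model on a strip with singular potentials.
\emph{J. Funct. Anal.} 94 (1990).

\bibitem[Llo69]{Llo69}
P.~Lloyd.
Exactly solvable model of electronic states in a three-dimensional disordered Hamiltonian: non-existence of localized states.
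\emph{J. Phys. C} 2 (1969).

\bibitem[OAI26]{OAI26}
OpenAI.
Pure-point spectrum for the two-dimensional Anderson model at every positive disorder.
Preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem[PF92]{PF92}
L.~Pastur and A.~Figotin.
\emph{Spectra of Random and Almost-Periodic Operators}.
Springer, 1992.

\bibitem[Sab26]{Sab26}
C.~Sabot.
The $\mathbb H^{2|2}$-model and the Anderson model with Cauchy potential: similarities and a conjectured relation.
arXiv:2611.27863.

\bibitem[Sch09]{Sch09}
J.~Schenker.
Eigenvector localization for random band matrices with power law band width.
\emph{Comm. Math. Phys.} 290 (2009).

\bibitem[SVW98]{SVW98}
C.~Shubin, R.~Vakilian, and T.~Wolff.
Some harmonic analysis questions suggested by Anderson--Bernoulli models.
\emph{Geom. Funct. Anal.} 8 (1998).

\bibitem[Yin26]{Yin26}
J.~Yin.
The localization scale of the block Anderson model in one dimension at arbitrary coupling and volume.
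arXiv:2611.09776.

\end{thebibliography}

\end{document}
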